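\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\St}{\mathrm{St}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}

\begin{document}

\title[Kloosterman sums and $PGL(2,q)$]{Bilinear forms with Kloosterman sums and tensor squares of $PGL(2,q)$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

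\begin{abstract}
We consider bilinear forms in the Kloosterman sums $S(am,n;p)$, where $p$ is a prime and the coefficients are arbitrary sequences supported on intervals. For intervals of the critical length $\sqrt p$, the best known saving over the trivial bound is $p^{-1/32}$. We prove a saving of $p^{-1/24+\eps}$, and we obtain the error term $p^{-1/40+\eps}$ for the second moment of twisted modular $L$-functions. Both results follow from a new spectral inequality for $PGL(2,q)$, whose exponent is best possible.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be an odd prime and write $e(x)=e^{2\pi i x}$. The \emph{Kloosterman sum} is
\[
S(m,n;p)=\sum_{x\in\F_p^*}e\Big(\frac{mx+nx^{-1}}{p}\Big).
\]
A classical theorem of Weil gives $|S(m,n;p)|\le 2\sqrt p$ when $p\nmid mn$. Applications often require cancellation among many such sums. Let $1\le M,N\le p$, let $a\in\F_p^*$, and let $(\alpha_m)$ and $(\beta_n)$ be complex sequences, supported on integers prime to $p$ in intervals of $M$ and $N$ consecutive integers. Put
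\[
\mathcal B(\alpha,\beta)=\sum_{m,n}\alpha_m\beta_nS(am,n;p).
\]
Weil's bound and the orthogonality of characters give the \emph{trivial bound}
\[
\mathcal B(\alpha,\beta)\ll\|\alpha\|\|\beta\|\min(\sqrt{MNp},\,p),
\]
where $\|\cdot\|$ is the $\ell^2$-norm. The two estimates meet at the critical length $M=N=\sqrt p$.

Kloosterman sums are matrix entries in a representation of $PGL(2,p)$. This leads to a question about the group $G=PGL(2,q)$, for an odd prime power $q$, acting on the projective line $PG(1,q)$. For a function $f:G\to\C$ and a unitary representation $\pi$, put
\[
\pi(f)=\sum_{g\in G}f(g)\pi(g),\qquad \kappa(f)=\max_{x,y\in PG(1,q)}\ \sum_{g:\ gx=y}|f(g)|.
\]
Thus $\kappa(f)$ is the largest mass that $|f|$ places on a coset of a point stabilizer. We study two problems.

\begin{enumerate}[I]
\item (Bilinear forms) By what power of $p$ can the trivial bound be improved at the critical length?
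\item (Spectral gap) What is the least $c$ such that $\|\pi(f)\|^2\ll\kappa(f)+q^c\|f\|_2$ whenever $\|f\|_1\le1$ and $\pi$ is irreducible of degree greater than one?
\end{enumerate}

Problem I has been attacked by several methods. In 2017, Kowalski, Michel and Sawin \cite{KMS1} obtained the saving $p^{-1/64}$ by means of $\ell$-adic cohomology. Shkredov \cite{Shk} bounded such forms through the action of $SL(2,p)$ on the projective line. For general moduli, Mili\'cevi\'c, Qin and Wu \cite{MQW} obtained the exponent $1/100$. Pascadi \cite{Pas} introduced a sixth moment method based on the representations of $SL(2,\Z/c\Z)$, which is very effective for suitable composite moduli but saves nothing for primes. The current record is due to Blomer and Pascadi \cite{BP}. They obtained the exponent $1/32$ for all moduli, and this was new for primes as well. Our first result improves their bound for prime moduli.

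\begin{theorem}\label{main1}
For every $\eps>0$,
\[
\mathcal B(\alpha,\beta)\ll_\eps\|\alpha\|\|\beta\|\,p^{1+\eps}\left(\frac{(MN)^{1/6}}{p^{5/24}}+\frac{(MN)^{1/12}}{p^{1/8}}+\Big(\frac{M+N}{p}\Big)^{1/6}\right).
\]
In particular, $\mathcal B(\alpha,\beta)\ll_\eps\|\alpha\|\|\beta\|\,p^{1-1/24+\eps}$ when $M,N\le\sqrt p$.
\end{theorem}

For $M=N$, Theorem \ref{main1} is nontrivial in the range $p^{9/20+\eps}<N<p^{5/8-\eps}$. It is stronger than \cite[Theorem 1.1]{BP} throughout the range $p^{13/28+\eps}<N<p^{7/12-\eps}$ in which that result is nontrivial. For shorter intervals one still has \cite{KMS2}, which applies when $N>p^{3/8+\eps}$. We do not determine the true exponent in Problem I, which is expected to be $1/4$.

Problem I was prompted by the second moment of twisted $L$-functions. A power saving in that moment was first obtained in \cite{BFKMM,KMS1}, with exponent $1/144$. The exponent was raised to $1/90$ in \cite{BP}, where it is noted that some further improvement is possible for special moduli or forms. Theorem \ref{main1} yields the following.

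\begin{theorem}\label{main2}
Let $f_1,f_2$ be cuspidal Hecke eigenforms for $SL(2,\Z)$ with the same root number, both holomorphic or both Maass forms. Then
\[
\frac1{p-2}\sum_{\substack{\chi\bmod p\\ \chi\ne\chi_0}}L(\tfrac12,f_1\times\chi)L(\tfrac12,f_2\times\bar\chi)=\mathrm{MT}+O_{f_1,f_2,\eps}(p^{-1/40+\eps}).
\]
Here $\mathrm{MT}=2L(1,f_1\times f_2)/\zeta(2)$ if $f_1\ne f_2$. If $f_1=f_2$, then $\mathrm{MT}=2L(1,\mathrm{sym}^2f_1)(\log p+c_{f_1})/\zeta(2)$ for a constant $c_{f_1}$.
\end{theorem}

We turn to Problem II. The representations in question have degree at least $q-1$, so Plancherel's formula gives $\|\pi(f)\|\ll q\|f\|_2$. Hence $c=1$ is admissible. This is the quasirandomness bound of Sarnak and Xue \cite{SX} and Gowers \cite{Gow}, and it is nontrivial for the uniform measure on a set with many more than $q^2$ elements. The methods of Helfgott \cite{Hel} and Bourgain and Gamburd \cite{BG} reach much smaller sets, but only with very small savings. We solve Problem II completely, and Theorems \ref{main1} and \ref{main2} are consequences of the solution.

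\begin{theorem}\label{main3}
Let $q$ be an odd prime power and let $\pi$ be an irreducible unitary representation of $PGL(2,q)$ of degree greater than one. If $\|f\|_1\le1$, then
\[
\|\pi(f)\|^2\ll\kappa(f)+q^{3/4}\|f\|_2,
\]
with an absolute implied constant.
\end{theorem}

The exponent $3/4$ cannot be lowered. Let $q=r^2$ and let $f$ be the uniform probability measure on $PGL(2,r)$. Then $\kappa(f)=1/(r+1)$ and $\|f\|_2\asymp q^{-3/4}$. This subgroup is intransitive on $PG(1,q)$, so $\|\pi(f)\|=1$ for the Steinberg representation. A point stabilizer shows that the term $\kappa(f)$ is needed too. Theorem \ref{main3} also applies to the nontrivial irreducible representations of $PSL(2,q)$, since each occurs in the restriction of some $\pi$ as above.

The proof of Theorem \ref{main3} adapts an idea of Long, Plaza, Sin and Xiang \cite{LPSX}, who classified the largest intersecting families in $PSL(2,q)$. They had to find the rank of an equivariant operator on ordered pairs of points. They observed that the module in question is nearly multiplicity-free for the larger group $PGL(2,q)$, and they expressed the resulting eigenvalues through hypergeometric sums ${}_4\F_3(1)$ over finite fields. Their module is essentially the tensor square of the Steinberg representation. We apply the same plan to a different operator on $\pi\otimes\pi$, for every $\pi$, and we need upper bounds for the eigenvalues where they needed nonvanishing. The argument rests on two facts.
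\begin{enumerate}
\item The square $|\langle\pi(g)u,v\rangle|^2$ is a matrix coefficient of $\pi\otimes\pi$, taken between product vectors. The mass of a product vector on a constituent is bounded by the norm of a partial transpose. Both devices are well known; see \cite{CHH} for the first and \cite{Mon} for the second.
\item Apart from a few constituents, the eigenvalues of this partial transpose are hypergeometric sums, and they are $O(q^{-1/2})$ by theorems of Deligne and Katz.
\end{enumerate}
It follows that a product vector must spread over $\gg q^{1/2}$ constituents, unless it is concentrated near a few points of the projective line. This extra multiplicity is what allows a sixth moment argument, of the kind introduced in \cite{Pas}, to succeed for primes.

Section 2 recalls the characters of $PGL(2,q)$ and proves the estimate for hypergeometric sums that we need. Section 3 introduces the operator and deals with its exceptional constituents. Section 4 reduces a character sum over $G\times G$ to a hypergeometric sum. Theorem \ref{main3} is proved in Section 5, and Theorems \ref{main1} and \ref{main2} in Section 6. Section 7 discusses what remains open.

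\section{Background}

In Sections 2 to 5 all implied constants are absolute. We assume that $q$ is large, since for bounded $q$ Theorem \ref{main3} follows from $\|f\|_1\le(q+1)\kappa(f)$.

\subsection{The group $PGL(2,q)$}

Write $F=\F_q$. Let $\phi$ be the quadratic character of $F^*$, and let $\psi$ be a nontrivial additive character of $F$. The group $G=PGL(2,q)$ has order $q^3-q$. It acts $2$-transitively on $PG(1,q)=F\cup\{\infty\}$, on the left, by M\"obius transformations. We write $U_x$ for the unipotent subgroup of order $q$ that fixes $x$.

All modules are unitary, and inner products are linear in the first variable. The linear characters of $G$ are $1$ and $\sgn=\phi\circ\det$. Every other irreducible character $\chi_\sigma$ has degree $d_\sigma\in\{q-1,q,q+1\}$, and we call it \emph{large}. All characters of $G$ are real. We write $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm.

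\begin{lemma}\label{HS}
Let $A$ be an endomorphism of a $G$-module. The restriction of $A$ to the sum of the large constituents has norm at most $\|A\|_{\HS}/\sqrt{q-1}$.
\end{lemma}

\begin{proof}
On this sum, each eigenspace of $A^*A$ is a submodule, so it has dimension at least $q-1$.
\end{proof}

\subsection{The characters of $PGL(2,q)$}

We put the character table (see \cite{PS} or \cite[Table 1]{LPSX}) in a form that treats its two series together. A \emph{quadratic algebra} $E$ is either $F\times F$, with sign $\epsilon_E=1$, or $\F_{q^2}$, with sign $\epsilon_E=-1$. It has a conjugation $a\mapsto\bar a$, a trace $\Tr$ and a norm $\Nm$. By a \emph{character of $E$} we mean a character $\theta$ of $E^*/F^*$. Note that $\theta(\bar a)=\theta(a)^{-1}$, and that $\phi\circ\Nm$ is the only character of $E$ of order two.

For $x\in F$ and $m\in F^*$, let $r_\theta(x,m)$ be the sum of $\theta(a)$ over all $a\in E^*$ with $\Tr a=x$ and $\Nm a=m$. Thus $|r_\theta|\le2$. Define class functions on $G$ by
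\[
r_\theta(g)=r_\theta(\tr g,\det g),\qquad R_\theta(g)=r_\theta(g)+\epsilon_E\,q\,\mathbf 1_{g=1}.
\]
They do not depend on the matrix chosen to represent $g$. The function $R_\theta$ equals $1+\epsilon_Eq$ at the identity and $1$ at the other unipotent elements. It equals $\theta(a)+\theta(a)^{-1}$ at an element with the characteristic polynomial of some $a\in E^*\setminus F^*$, and it vanishes elsewhere.

If $\theta^2\ne1$, then $\epsilon_ER_\theta$ is irreducible. It belongs to the principal series if $\epsilon_E=1$, and it is cuspidal if $\epsilon_E=-1$. The only other large characters are the Steinberg character $\St$ and $\St\cdot\sgn$, and
\begin{equation}\label{reducible}
R_1=1+\epsilon_E\St,\qquad R_{\phi\circ\Nm}=\sgn\cdot(1+\epsilon_E\St).
\end{equation}
When $\epsilon_E=1$, the character $R_\theta$ is induced from the character $\theta$ of a point stabilizer.

Let $\Gamma$ be the sum of all the large characters. This is the Gelfand--Graev character. It equals $q^2-1$ at the identity, $-1$ at the other unipotent elements, and $0$ elsewhere. Comparing values gives
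\begin{equation}\label{squares}
R_\theta^2=\Gamma+R_{\theta^2}+R_1,\qquad \St^2=\Gamma+1.
\end{equation}

\subsection{Hypergeometric sums over finite fields}\label{sec:hyp}

Let $A$ be a product of finite extensions of $F$ of total degree $n$, and let $\chi$ be a character of $A^*$. We use the following results of Deligne and Katz \cite[Chapters 4 and 7, and Section 8.8]{Katz}. The function
\[
t\mapsto(-1)^{n-1}\sum_{a\in A^*,\ \Nm a=t}\chi(a)\psi(\Tr a)
\]
is the trace function of a lisse sheaf on $\mathbb G_m$ of rank $n$, pure of weight $n-1$. Over a field that splits $A$, the character $\chi$ has $n$ components, and the sheaf becomes the Kloosterman sheaf attached to them. It is geometrically irreducible and tame at $0$, and all its slopes at $\infty$ equal $1/n$. The inertia group at $0$ fixes a nonzero vector if and only if some component is trivial.

Let $\theta_1,\theta_2,\theta$ be characters of quadratic algebras $E_1,E_2,E$. Put
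\[
X=\{(a,b,r,s)\in E_1^*\times E_2^*\times E^*\times E^*:\ \Nm a\Nm b=\Nm r\Nm s\}.
\]
On $X$ define $\omega=\theta_1(a)\theta_2(b)\theta(s)^2$, and let
\[
\cH=\sum_{X}\omega\cdot\psi(\Tr a+\Tr b-\Tr r-\Tr s).
\]
This is a hypergeometric sum of type ${}_4\F_3(1)$. Up to normalization, the sums in \cite{LPSX} are the case in which all three algebras are split, $\theta=1$ and $\theta_2$ has order two.

\begin{proposition}\label{deligne}
If $\theta_1$ and $\theta_2$ are nontrivial, then $|\cH|\le4q^{7/2}$.
\end{proposition}

\begin{proof}
Let $\mathcal F_1$ be the sheaf attached to $E_1\times E_2$ and $(\theta_1,\theta_2)$. Let $\mathcal F_2$ be the sheaf attached to $E\times E$ and $(1,\theta^{-2})$. Then $\cH$ is $q^3$ times the sum over $F^*$ of the trace function of $\mathcal G=\mathcal F_1\otimes\mathcal F_2^\vee$, which is pure of weight $0$.

The components of $(\theta_1,\theta_2)$ are all nontrivial, while $(1,\theta^{-2})$ has a trivial component. So $\mathcal F_1$ and $\mathcal F_2$ are not geometrically isomorphic, and $H^2_c(\mathbb G_m,\mathcal G)=0$. The sheaf $\mathcal G$ has rank $16$, is tame at $0$, and has slopes at most $1/4$ at $\infty$. The Euler--Poincar\'e formula gives $\dim H^1_c(\mathbb G_m,\mathcal G)\le4$. By Deligne's theorem \cite{Del}, the eigenvalues of Frobenius on this space have modulus at most $q^{1/2}$.
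\end{proof}

\section{An endomorphism of the tensor square}

Fix a large irreducible representation $\pi$ on a space $V$. Twisting by $\sgn$ only multiplies $f$ by $\sgn$ in Theorem \ref{main3}, so we assume that $\pi\neq\St\cdot\sgn$. Then either $\chi_\pi=\epsilon_ER_\theta$ with $\theta^2\ne1$, or $\pi=\St$. In the second case we put $E=F\times F$ and $\theta=1$.

\subsection{The module $V\otimes V$}

Let $V_x$ be the space of $U_x$-fixed vectors, and let $P_x$ be the orthogonal projection onto it. The dimension $m_\pi$ of $V_x$ is $0$, $1$ or $2$, according as $\pi$ is cuspidal, Steinberg or in the principal series. By Schur's lemma,
\begin{equation}\label{frame}
\sum_{x\in PG(1,q)}P_x=\frac{m_\pi(q+1)}{d_\pi}I\le2I.
\end{equation}

Define a set $\cE$ of \emph{exceptional} characters as follows. If $\pi=\St$, then $\cE=\{\St\}$. Otherwise $\cE$ consists of $\St$ and the unique large constituent of $R_{\theta^2}$. A large character outside $\cE$ is called \emph{ordinary}. We also need the $G$-module
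\[
Y=\bigoplus_{x\in PG(1,q)}V_x\otimes V_x,
\]
where the sum is an external orthogonal direct sum.

\begin{lemma}\label{decomp}
\begin{enumerate}
\item Each ordinary character occurs once in $V\otimes V$ and does not occur in $Y$.
\item Each exceptional character occurs exactly $m_\pi$ times in both modules.
\item Each linear character occurs at most once in $V\otimes V$. If $\St\cdot\sgn$ is ordinary, then $\theta^2$ does not have order two and $\sgn$ does not occur in $V\otimes V$.
\end{enumerate}
\end{lemma}

\begin{proof}
The multiplicities in $V\otimes V$ can be read from \eqref{reducible} and \eqref{squares}. The module $Y$ is induced from $V_x\otimes V_x$. It is zero if $\pi$ is cuspidal, and it has character $1+\St$ if $\pi=\St$. In the principal series the stabilizer of $x$ acts on $V_x$ by $\theta\oplus\theta^{-1}$, so $Y$ has character $2R_{\theta^2}+2R_1$.
\end{proof}

\subsection{The operator $Q_\sigma$}

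Since $\chi_\pi$ is real, there is an antiunitary map $v\mapsto v'$ of $V$ that commutes with $G$. It preserves each $V_x$, and $\langle\pi(g)u',v'\rangle$ is the complex conjugate of $\langle\pi(g)u,v\rangle$.

\begin{definition}
For an irreducible character $\sigma$, define operators on $V\otimes V$ by
\[
\Pi_\sigma=\frac{d_\sigma}{|G|}\sum_{g\in G}\chi_\sigma(g)\,\pi(g)\otimes\pi(g),\qquad
Q_\sigma=\frac{d_\sigma}{|G|}\sum_{g\in G}\chi_\sigma(g)\,\pi(g)\otimes\pi(g^{-1}).
\]
\end{definition}

Thus $\Pi_\sigma$ is the projection onto the $\sigma$-isotypic component, and $Q_\sigma$ is its partial transpose.

\begin{lemma}\label{Q}
The operator $Q_\sigma$ is a $G$-endomorphism of $V\otimes V$, and
\begin{equation}\label{transpose}
\langle Q_\sigma(v_1\otimes v_2),v_3\otimes v_4\rangle=\langle\Pi_\sigma(v_1\otimes v_4'),v_3\otimes v_2'\rangle.
\end{equation}
In particular, $\|Q_\sigma\|_{\HS}=\|\Pi_\sigma\|_{\HS}$. If $\lambda$ is linear and $u,v$ are unit vectors, then $\|\Pi_\lambda(u\otimes v)\|^2\le1/d_\pi$.
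\end{lemma}

\begin{proof}
The first claim holds because $\chi_\sigma$ is a class function. Equation \eqref{transpose} follows from $\langle\pi(g^{-1})v_2,v_4\rangle=\langle\pi(g)v_4',v_2'\rangle$. Letting the $v_i$ run over an orthonormal basis gives the equality of norms. Finally, $\|\Pi_\lambda(u\otimes v)\|^2$ is the average of $\lambda(g)\langle\pi(g)u,u\rangle\langle\pi(g)v,v\rangle$ over $G$. It is at most $1/d_\pi$ by the Cauchy--Schwarz inequality and Schur orthogonality.
\end{proof}

\subsection{The exceptional constituents}

Let $Z$ be the sum of the exceptional isotypic components of $V\otimes V$. These may have multiplicity two, so Schur's lemma does not diagonalize $Q_\sigma$ on $Z$. Instead we compare $Z$ with $Y$. Put
\[
D=\sum_{x\in PG(1,q)}P_x\otimes P_x.
\]
By \eqref{frame}, we have $0\le D\le2I$.

\begin{lemma}\label{exceptional}
\begin{enumerate}
\item The $G$-endomorphism $D$ vanishes on the ordinary constituents, and $\|(D-I)|_Z\|\ll q^{-1/2}$.
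\item If $\sigma$ is ordinary, then $\|Q_\sigma|_Z\|\ll q^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J:Y\to V\otimes V$ be the sum of the inclusions. It is a $G$-homomorphism and $JJ^*=D$. By Lemma \ref{decomp}, $D$ vanishes on the ordinary constituents.

The diagonal blocks of $J^*J-I$ are zero. The block indexed by $x\ne y$ has Hilbert--Schmidt norm $\tr(P_xP_y)$. By $2$-transitivity this number does not depend on the pair, and \eqref{frame} shows that it is at most $4/q$. Hence $\|J^*J-I\|_{\HS}\ll1$.

Let $Y'$ be the sum of the large constituents of $Y$. By Lemma \ref{HS}, we have $J^*J=I+O(q^{-1/2})$ on $Y'$. In particular $J$ is injective on $Y'$, and Lemma \ref{decomp}(2) gives $J(Y')=Z$. So $D|_Z$ has the same spectrum as $J^*J|_{Y'}$, which proves (1).

For (2), choose an orthonormal basis of each $V_x$. By \eqref{transpose}, the matrix entries of $J^*Q_\sigma J$ have the form
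\[
\langle\Pi_\sigma(v_1\otimes v_4'),\Pi_\sigma(v_3\otimes v_2')\rangle,
\]
with unit vectors $v_1,v_2\in V_x$ and $v_3,v_4\in V_y$. If $x=y$ the entry is zero, because $\Pi_\sigma J=0$. If $x\neq y$, then $\|\Pi_\sigma(v_1\otimes v_4')\|^2\le\tr(\Pi_\sigma(P_x\otimes P_y))$. This trace is the same for all pairs $x\ne y$. By \eqref{frame}, its sum over these pairs is at most $4d_\sigma$, so it is at most $4/q$. The same bound holds for $v_3\otimes v_2'$.

Thus $J^*Q_\sigma J$ has $O(q^2)$ entries, each of modulus at most $4/q$. By Lemma \ref{HS}, its norm on $Y'$ is $O(q^{-1/2})$. Since $J:Y'\to Z$ has a bounded inverse, (2) follows.
\end{proof}

\section{The character sum $\sum_{g,h}R_{\theta_1}(g)R_{\theta_2}(h)R_\theta(gh)R_\theta(g^{-1}h)$}

The eigenvalues of $Q_\sigma$ on the ordinary constituents will be multiples of the sums
\[
T=\sum_{g,h\in G}R_{\theta_1}(g)R_{\theta_2}(h)R_\theta(gh)R_\theta(g^{-1}h).
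\]
Throughout this section, $\theta_1,\theta_2,\theta$ are characters of $E_1,E_2,E$ that satisfy
\begin{equation}\label{hypothesis}
\theta_1,\theta_2\ne1,\quad\text{and if $\theta^2$ has order two, then neither $\theta_1$ nor $\theta_2$ does.}
\end{equation}
We first replace $T$ by a sum over the field. For $m,n\in F^*$ and $x,y,z\in F$, put
\[
\rho(m,n,x,y,z)=r_{\theta_1}(x,m)\,r_{\theta_2}(y,n)\,r_\theta(z,mn)\,r_\theta(xy-z,mn),
\]
and let $T_0$ be the sum of $\rho$ over all such tuples.

\begin{lemma}\label{tofield}
We have $T=\dfrac{q^3-q}{(q-1)^2}\,T_0+O(q^4)$.
\end{lemma}

\begin{proof}
Expand each factor $R$ of $T$ as $r\pm q\mathbf 1$. A term with exactly one indicator contributes $O(q|G|)=O(q^4)$. If two of $g,h,gh,g^{-1}h$ are the identity, then either $g=h=1$ or $g=h$ is one of the $q^2$ involutions. These pairs also contribute $O(q^4)$. So we may replace every $R$ by $r$.

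Now lift $g$ and $h$ to $GL(2,q)$, and replace $g^{-1}$ by its scalar multiple $(\tr g)I-g$. Put
\[
m=\det g,\quad n=\det h,\quad x=\tr g,\quad y=\tr h,\quad z=\tr gh.
\]
The summand becomes $\rho(m,n,x,y,z)$. Let $\nu(m,n,x,y,z)$ be the number of pairs $(g,h)$ with these invariants. It suffices to show that
\begin{equation}\label{discrepancy}
\sum\big(\nu-(q^3-q)\big)\rho\ll q^6.
\end{equation}

\textbf{Case 1: $x^2=4m$.} Put $\lambda=x/2$. There are $q^2-1$ nonscalar choices of $g$, each conjugate to $\lambda\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. For that matrix, $z=\lambda(y+h_{21})$. If $z\ne\lambda y$, then $g$ is nonscalar and $h_{21}$ is a prescribed nonzero element. There are then $q$ choices of $h$, so $\nu=q^3-q$.

There are $O(q^3)$ tuples with $z=\lambda y$. For these, a nonscalar $g$ allows at most $2q$ choices of $h$, and the scalar $g$ allows $O(q^2)$ choices. So $\nu\ll q^3$, and Case 1 contributes $O(q^6)$ to \eqref{discrepancy}.

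\textbf{Case 2: $x^2\ne4m$.} Here $L=F[g]$ is a quadratic algebra, of sign $\epsilon$ say, and there are $q(q+\epsilon)$ choices of $g$. Identify $F^2$ with $L$, and let $j$ be the conjugation of $L$. Then $g$ is multiplication by some $a\in L^*\setminus F^*$. Every matrix is uniquely of the form $h=\ell+\ell'j$ with $\ell,\ell'\in L$, and
\[
y=\Tr\ell,\qquad z=\Tr(a\ell),\qquad n=\Nm\ell-\Nm\ell'.
\]
The first two equations give a bijection between pairs $(y,z)$ and elements $\ell$. The equation $\Nm\ell'=w$ has $q-\epsilon+\epsilon q\mathbf 1_{w=0}$ solutions. Hence
\[
\nu=q^3-q+\epsilon q^2(q+\epsilon)\,\mathbf 1_{\Nm\ell=n}.
\]
For $w\in L^*$, abbreviate $r(\Tr w,\Nm w)$ to $r(w)$. Each pair $(x,m)$ arises from two values of $a$. So the contribution of the algebra $L$ to \eqref{discrepancy} is $\frac12\epsilon q^2(q+\epsilon)$ times
\begin{equation}\label{torus}
\sum_{a\in L^*\setminus F^*}\ \sum_{\ell\in L^*}r_{\theta_1}(a)\,r_{\theta_2}(\ell)\,r_\theta(a\ell)\,r_\theta(\bar a\ell).
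\end{equation}
Only $O(q^3)$ pairs $(a,\ell)$ have one of $a,\ell,a\ell,\bar a\ell$ in $F^*$. For all other pairs the summand vanishes unless $E_1\cong E_2\cong E\cong L$. In that case it equals
\[
(\theta_1+\theta_1^{-1})(a)\cdot(\theta_2+\theta_2^{-1})(\ell)\cdot\big((\theta^2+\theta^{-2})(a)+(\theta^2+\theta^{-2})(\ell)\big).
\]
This expression sums to zero over $L^*\times L^*$, because $\theta_1$ and $\theta_2$ are nontrivial. So \eqref{torus} is $O(q^3)$, and \eqref{discrepancy} follows.
\end{proof}

Next we identify $T_0$ with the hypergeometric sum of Section \ref{sec:hyp}.

\begin{lemma}\label{tohyp}
We have $T_0=(1-q^{-1})^2\,\cH+O(q^3)$.
\end{lemma}

\begin{proof}
By definition, $T_0$ is the sum of $\theta_1(a)\theta_2(b)\theta(cd)$ over all $a\in E_1^*$, $b\in E_2^*$ and $c,d\in E^*$ with
\[
\Nm c=\Nm d=\Nm a\Nm b,\qquad\Tr c+\Tr d=\Tr a\Tr b.
\]
By Hilbert's Theorem 90, the map $(r,s)\mapsto(c,d)=(rs,\bar rs)$ sends $E^*\times E^*$ onto the set of pairs of equal norm, with fibers of size $q-1$. Under this map $\theta(cd)=\theta(s)^2$ and $\Tr c+\Tr d=\Tr r\Tr s$. Write $x_1,x_2,x_3,x_4$ for the traces of $a,b,r,s$. Then
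\begin{equation}\label{T0}
(q-1)T_0=\sum_X\omega\cdot\mathbf 1_{x_1x_2=x_3x_4}.
\end{equation}

The group of all $t\in(F^*)^4$ with $t_1t_2=t_3t_4$ acts on $X$ by scaling the four coordinates, and it preserves $\omega$. Averaging over this group gives
\[
(q-1)^3\cH=\sum_X\omega\cdot k,\qquad k=\sum_t\psi(t_1x_1+t_2x_2-t_3x_3-t_4x_4).
\]
Let $\delta_i=\mathbf 1_{x_i=0}$. To evaluate $k$, first sum over all $t\in F^4$ with $t_1t_2=t_3t_4$, detecting this equation with additive characters. Then subtract the terms with $t_1t_2=t_3t_4=0$. The result is
\[
k=q^2\,\mathbf 1_{x_1x_2=x_3x_4}+q^3\delta_1\delta_2\delta_3\delta_4-q-(q\delta_1+q\delta_2-1)(q\delta_3+q\delta_4-1).
\]
By \eqref{T0}, the first term contributes $q^2(q-1)T_0$. The second contributes $O(q^6)$, since $X$ has $O(q^3)$ points at which all four traces vanish.

The rest of $k$ is a linear combination of products $AB$, where $A\in\{1,\delta_1,\delta_2\}$ and $B\in\{1,\delta_3,\delta_4\}$. We claim that $\sum_X\omega AB=0$. Detect the norm condition with the characters $\chi$ of $F^*$. For each $\chi$ the sum splits into four factors, one for each of $a,b,r,s$. One of the first two factors is a complete sum of $\theta_i\cdot(\chi\circ\Nm)$ over $E_i^*$. It vanishes unless $\theta_i=\bar\chi\circ\Nm$. Restricting this equation to $F^*$ gives $\chi^2=1$, so it forces $\chi=\phi$ and $\theta_i$ to have order two.

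In that case, one of the last two factors is a complete sum of $\phi\circ\Nm$ or of $\theta^2\cdot(\phi\circ\Nm)$ over $E^*$. Both sums vanish, the second by \eqref{hypothesis}. This proves the claim. Hence $(q-1)^3\cH=q^2(q-1)T_0+O(q^6)$.
\end{proof}

Combining Lemmas \ref{tofield} and \ref{tohyp} with Proposition \ref{deligne} gives the estimate that we need.

\begin{proposition}\label{Tbound}
Under the hypothesis \eqref{hypothesis}, we have $T\ll q^{9/2}$.
\end{proposition}

\section{The restriction of $Q_\sigma$ to the ordinary constituents}

We return to the notation of Section 3.

\begin{lemma}\label{ordinary}
If $\sigma$ and $\tau$ are ordinary, then $Q_\sigma$ acts on the constituent $\tau$ of $V\otimes V$ as a scalar of modulus $O(q^{-1/2})$.
\end{lemma}

\begin{proof}
The character $\tau$ occurs once. By Schur's lemma, $Q_\sigma$ acts on it as the scalar
\[
\frac{\tr(Q_\sigma\Pi_\tau)}{d_\tau}=\frac{d_\sigma}{|G|^2}\sum_{g,h\in G}\chi_\sigma(g)\chi_\tau(h)\chi_\pi(gh)\chi_\pi(g^{-1}h).
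\]
We show that the last sum is $\pm T$ for suitable $\theta_1$ and $\theta_2$.

Since $\St$ is exceptional, either $\chi_\sigma=\pm R_{\theta_1}$ with $\theta_1^2\neq1$, or $\chi_\sigma=\St\cdot\sgn=R_{\theta_1}-\sgn$ with $\theta_1$ the character of $F\times F$ of order two. The same holds for $\tau$, with a character $\theta_2$. Suppose that the second possibility occurs for $\sigma$ or $\tau$. By Lemma \ref{decomp}(3), $\theta^2$ does not have order two and $\Pi_\sgn=0$. By Lemma \ref{Q}, also $Q_\sgn=0$. So the terms involving $\sgn$ sum to zero. In every case \eqref{hypothesis} holds, and we may replace $\chi_\sigma$ and $\chi_\tau$ by $\pm R_{\theta_1}$ and $\pm R_{\theta_2}$.

If $\pi\ne\St$, the sum is now $\pm T$. If $\pi=\St$, write $\chi_\pi=R_1-1$ and expand. In each of the three extra terms, the sum over $g$ pairs $R_{\theta_1}$ with a linear combination of matrix coefficients of $1$ and $\St$. Neither is a constituent of $R_{\theta_1}$, so these terms vanish.

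By Proposition \ref{Tbound}, the scalar is $O(q\cdot q^{-6}\cdot q^{9/2})=O(q^{-1/2})$.
\end{proof}

\begin{theorem}\label{spread}
If $u\in V$ is a unit vector and $\sigma$ is ordinary, then
\[
\|\Pi_\sigma(u\otimes u')\|^2\ll q^{-1/2}.
\]
\end{theorem}

\begin{proof}
By \eqref{transpose}, the left side equals $\langle Q_\sigma(u\otimes u),u\otimes u\rangle$. By Lemmas \ref{exceptional} and \ref{ordinary}, the operator $Q_\sigma$ has norm $O(q^{-1/2})$ on the sum of the large constituents. On the linear constituents its norm is at most $\|Q_\sigma\|_{\HS}=\sqrt{d_\sigma}$. By Lemma \ref{Q}, the component of $u\otimes u$ there has squared norm at most $2/d_\pi$. So the linear constituents also contribute $O(q^{-1/2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Let $u,v\in V$ be unit vectors. Put $\xi=u\otimes u'$ and $\eta=v\otimes v'$, and let $G$ act diagonally. Then
\[
|\langle\pi(g)u,v\rangle|^2=\langle g\xi,\eta\rangle.
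\]
We split the right side according to the type of constituent. The linear constituents contribute $O(1/q)$, by Lemma \ref{Q}. By Lemma \ref{exceptional}(1), the exceptional ones contribute $\langle gD\xi,\eta\rangle+O(q^{-1/2})$; here we use that $D$ is bounded on the linear constituents. Since $\pi(g)P_x=P_{gx}\pi(g)$,
\[
\langle gD\xi,\eta\rangle=\sum_x|\langle\pi(g)P_xu,v\rangle|^2\le\sum_x\|P_xu\|^2\|P_{gx}v\|^2.
\]
The ordinary constituents contribute $\Phi(g)=\sum_\sigma\langle g\Pi_\sigma\xi,\Pi_\sigma\eta\rangle$. Each of them occurs once, so Schur orthogonality and Theorem \ref{spread} give
\[
\sum_{g\in G}|\Phi(g)|^2=|G|\sum_{\sigma\text{ ordinary}}\frac{\|\Pi_\sigma\xi\|^2\|\Pi_\sigma\eta\|^2}{d_\sigma}\ll q^2\cdot q^{-1/2}\sum_\sigma\|\Pi_\sigma\eta\|^2\le q^{3/2}.
\]
Using $\|f\|_1\le1$, the Cauchy--Schwarz inequality and \eqref{frame}, we obtain
\begin{align*}
|\langle\pi(f)u,v\rangle|^2&\le\sum_g|f(g)|\,|\langle\pi(g)u,v\rangle|^2\\
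&\le\kappa(f)\sum_{x,y}\|P_xu\|^2\|P_yv\|^2+\sum_g|f(g)\Phi(g)|+O(q^{-1/2})\\
&\ll\kappa(f)+q^{3/4}\|f\|_2+q^{-1/2}.
\end{align*}
If $\|f\|_2\ge q^{-5/4}$, the last term is absorbed by the second. Otherwise Plancherel's formula gives $\|\pi(f)\|^2\ll q^2\|f\|_2^2\le q^{3/4}\|f\|_2$.
\end{proof}

\section{Bilinear forms and twisted $L$-functions}

From now on $q=p$, and implied constants may depend on $\eps$. The value of $\eps$ may change from line to line.

\subsection{Kloosterman sums as matrix entries}

Realize $\pi=\St$ on the functions on $PG(1,p)$ with sum zero, by $(\pi(g)v)(x)=v(g^{-1}x)$. For $m\in\F_p^*$, define $e_m(x)=p^{-1/2}e(mx/p)$ for $x\in\F_p$ and $e_m(\infty)=0$. These vectors are orthonormal. Put
\[
t(h)=\begin{pmatrix}1&h\\0&1\end{pmatrix},\qquad w=\begin{pmatrix}0&-a\\1&0\end{pmatrix}.
\]
Then $w$ is an involution in $G$, and
\begin{equation}\label{entries}
\pi(t(h))e_m=e(-mh/p)\,e_m,\qquad\langle\pi(w)e_m,e_n\rangle=\frac{S(am,n;p)}p.
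\end{equation}
The first step below follows \cite{Pas}, as does the use of the divisor bound to count words.

\begin{proof}[Proof of Theorem \ref{main1}]
Choose $m_0$ and $n_0$ in the two intervals. Put $H_1=\max(1,\lfloor p/(10M)\rfloor)$ and $H_2=\max(1,\lfloor p/(10N)\rfloor)$, so that $H_1\asymp p/M$ and $H_2\asymp p/N$. Define
\[
\Omega_1=\frac1{H_1}\sum_{h=1}^{H_1}e(m_0h/p)\,\pi(t(h)),\qquad\Omega_2=\frac1{H_2}\sum_{h=1}^{H_2}e(n_0h/p)\,\pi(t(h)).
\]
By \eqref{entries}, each $e_m$ with $m$ in the first interval is an eigenvector of $\Omega_1$, with eigenvalue of modulus at least $1/2$. The same holds for $\Omega_2^*$ and the second interval. Hence
\begin{equation}\label{toK}
|\mathcal B(\alpha,\beta)|\le4p\,\|\alpha\|\|\beta\|\,\|K\|,\qquad K=\Omega_2\,\pi(w)\,\Omega_1.
\end{equation}

We have $\|K\|^3=\|KK^*K\|$. Expanding this product gives
\[
KK^*K=\sum_{\mathbf h}c_0(h_0)c_1(h_1)c_2(h_2)c_3(h_3)\,\pi(g_{\mathbf h}),\qquad g_{\mathbf h}=t(h_0)\,w\,t(h_1)\,w\,t(h_2)\,w\,t(h_3).
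\]
Each $c_i$ has $\ell^1$-norm at most $1$. The sequences $c_1$ and $c_3$ are supported on $[-H_1,H_1]$ and bounded by $1/H_1$. The sequences $c_0$ and $c_2$ are supported on $[-H_2,H_2]$ and bounded by $1/H_2$. Distinct integers in either range are distinct modulo $p$.

Put $\Delta=1/H_1+1/H_2$. The tuples with $h_1h_2\equiv0$ or $h_1h_2\equiv a\pmod p$ have total weight $O(\Delta)$. Write the sum over the remaining tuples as $\pi(f)$. Then $\|f\|_1\le1$ and $\|K\|^3\le\|\pi(f)\|+O(\Delta)$.

We first bound $\kappa(f)$. If $x\ne\infty$, then the equation $g_{\mathbf h}x=y$ determines $h_3$ from $h_0,h_1,h_2$. If $x=\infty$, then $t(h_2)wt(h_3)x=h_2$, so the equation determines $h_2$ from $h_0,h_1$. Hence $\kappa(f)\le\Delta$.

Next we bound $\|f\|_2$. A direct calculation gives
\[
w\,t(h_1)\,w\,t(h_2)\,w=\begin{pmatrix}-ah_2&a^2\\h_1h_2-a&-ah_1\end{pmatrix}.
\]
So $g_{\mathbf h}$ is represented by a matrix with determinant $a^3$ and lower left entry $h_1h_2-a$. A given element of $G$ determines this entry up to sign, which leaves at most two values of $h_1h_2$ modulo $p$. Since $0<|h_1h_2|\le H_1H_2$, the divisor bound leaves $O(p^\eps(1+H_1H_2/p))$ pairs $(h_1,h_2)$. The lower left entry is nonzero, so the points $g_{\mathbf h}\infty$ and $g_{\mathbf h}^{-1}\infty$ are finite, and they then determine $h_0$ and $h_3$. Therefore
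\[
\|f\|_2^2\le\|f\|_\infty\ll\frac{p^\eps}{(H_1H_2)^2}\Big(1+\frac{H_1H_2}p\Big).
\]
Theorem \ref{main3} now gives
\[
\|K\|^6\ll\Delta+p^{3/4}\|f\|_2\ll p^\eps\left(\frac{M+N}p+\frac{MN}{p^{5/4}}+\frac{(MN)^{1/2}}{p^{3/4}}\right).
\]
The theorem follows from \eqref{toK}.
\end{proof}

\subsection{The second moment}

Implied constants may now also depend on $f_1$ and $f_2$. Let $\lambda_1$ and $\lambda_2$ denote their Hecke eigenvalues. Let $W_1,W_2$ be smooth functions supported on $[1/2,2]$, with $W_i^{(j)}\ll_jp^{j\eps}$. Put
\[
B^\pm(M,N)=\frac1{\sqrt{MN}}\sum_{m,n}\lambda_1(m)\lambda_2(n)W_1\Big(\frac mM\Big)W_2\Big(\frac nN\Big)\Big(\mathbf 1_{n\equiv\pm m\,(p),\ n\ne m}-\frac1p\Big).
\]
We quote the following reduction and estimates.

\begin{lemma}[Blomer, Fouvry, Kowalski, Michel and Mili\'cevi\'c {\cite[Sections 3 and 6]{BFKMM}}]\label{reduction}
The error term in Theorem \ref{main2} is $O(p^\eps(p^{-1/4}+\sup|B^\pm(M,N)|))$. The supremum is over both signs, both orders of $f_1,f_2$, the weights $W_i$, and $1\le M\le N$ with $MN\le p^{2+\eps}$. In this range,
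\begin{align}
B^\pm(M,N)&\ll p^{\eps}N^{7/64}\,\frac{\sqrt{MN}}p,\label{trivialB}\\
B^\pm(M,N)&\ll p^\eps\left(\Big(\frac N{pM}\Big)^{1/4}+\Big(\frac N{pM}\Big)^{1/2}+p^{-1/2+7/64}\right).\label{shiftedB}
\end{align}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main2}]
If $N/M\le p^{9/10}$, then \eqref{shiftedB} gives $B^\pm(M,N)\ll p^{-1/40+\eps}$. So we assume that $N/M>p^{9/10}$. Then $M\le p^{11/20+\eps}$, and no term of $B^\pm(M,N)$ has $m=n$. If $N\le p^{6/5}$, then $M\le p^{3/10}$, and \eqref{trivialB} gives $B^\pm(M,N)\ll p^{-1/10}$.

Finally, let $N>p^{6/5}$. Detect the congruence with additive characters, and apply the Voronoi formula to the sum over $n$, as in \cite{BFKMM}. Up to a negligible error, $B^\pm(M,N)$ becomes a sum of at most two expressions
\[
\frac1{\sqrt{MN}}\cdot\frac N{p^2}\sum_{m\le2M}\ \sum_{n\le N^*}\lambda_1(m)W_1\Big(\frac mM\Big)\lambda_2(n)\widetilde W\Big(\frac{nN}{p^2}\Big)S(\pm m,n;p).
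\]
Here $N^*=p^{2+\eps}/N$, and $\widetilde W\ll p^\eps$ is a Bessel transform of $W_2$. We have $N^*\le p^{4/5+\eps}$ and $MN^*\le p^{11/10+\eps}$. By the Rankin--Selberg bound, the two coefficient sequences have norms $O(M^{1/2})$ and $O(p^{1+\eps}N^{-1/2})$. Theorem \ref{main1} therefore gives
\[
B^\pm(M,N)\ll p^\eps\big(p^{11/60-5/24}+p^{11/120-1/8}+p^{-1/30}\big)\ll p^{-1/40+\eps}.
\]
An application of Lemma \ref{reduction} finishes the proof.
\end{proof}

\section{Conclusions}

We have shown that the optimal exponent in Problem II is $3/4$. The proof uses the nearly multiplicity-free structure of tensor squares of $PGL(2,q)$-modules, together with hypergeometric sums, in the manner of \cite{LPSX}. For prime moduli it raises the saving in Problem I from $p^{-1/32}$ to $p^{-1/24+\eps}$, and the saving in the second moment of twisted $L$-functions to $p^{-1/40+\eps}$.

Problem I is not closed by these results. A random matrix model suggests the saving $p^{-1/4+\eps}$. Moreover, the results of \cite{BP} hold for all moduli, and we have treated only primes.

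One route to further progress is through Theorem \ref{spread}. The example that shows its exponent to be sharp comes from a subfield, and a prime field has no proper subfields. This suggests the following.

\begin{conjecture}
If $q$ is prime, $u\in V$ is a unit vector and $\sigma$ is ordinary, then $\|\Pi_\sigma(u\otimes u')\|^2\ll_\eps q^{-1+\eps}$ for every $\eps>0$.
\end{conjecture}

With this estimate in place of Theorem \ref{spread}, the arguments of Sections 5 and 6 would give the saving $p^{-1/12+\eps}$ at the critical length.

\end{document}
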